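\documentclass[11pt,a4paper]{article}
\usepackage[hmargin=25mm,vmargin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{qtn*}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bh}{\mathbf h}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Continuity of the phase transition for disordered\\ long-range ferromagnets on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the phase transition of the Ising, XY and Heisenberg ferromagnets with quenched disorder on $\Z^d$, $d\geq1$, is continuous whenever the interaction has a tail of order at least $|x-y|^{-d-\alpha}$ with $\alpha<d$. The disorder may have any strength, site and bond dilution are allowed, and the short-range part of the environment may be arbitrarily correlated. The magnetisation is H\"older continuous in the temperature and in the field, and it coincides with the long-range order parameter at zero field. The proof compares the model, one scale at a time, with a block mean-field model. The latter is controlled by a strict form of the Schwarz lemma that follows from the Lee--Yang theorem. Finally, we show that the threshold is sharp: for every $\alpha>d$ there is an ergodic environment in which the Ising magnetisation jumps.
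\end{abstract}

\section{Introduction}

Let $d,N\geq1$ and let $|\cdot|_\infty$ be the supremum norm on $\Z^d$. Fix $\alpha,c_0>0$ and an even, summable function $w$ on $\Z^d\setminus\{0\}$ such that
\begin{equation}\label{eq:tail}
w(x)\geq c_0|x|_\infty^{-d-\alpha}.
\end{equation}
We consider random couplings of the form
\begin{equation}\label{eq:J}
J_{xy}=\eta_x\eta_y\big(\xi_{xy}\,w(x-y)+K_{xy}\big),
\end{equation}
indexed by unordered pairs of distinct vertices, under the following assumptions.
\begin{itemize}
\item The variables $\eta_x\in\{0,1\}$ and $K_{xy}\geq0$ are jointly stationary and ergodic, with $\rho:=\PP[\eta_0=1]>0$ and $\sum_y\E[K_{0y}]<\infty$.
\item The variables $\xi_{xy}\geq0$ are i.i.d., independent of $(\eta,K)$, with mean $1$ and finite variance $\varsigma^2\geq0$.
\end{itemize}
A vertex $x$ is \emph{occupied} if $\eta_x=1$. Given $\Lambda\subset\Z^d$ finite, the spin $O(N)$ model on $\Lambda$ at inverse temperature $\beta\geq0$ and field $h\geq0$ is the probability measure on $(\mathbb S^{N-1})^\Lambda$ given by
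\[
\frac1{Z_\Lambda(\beta,h)}\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda}J_{xy}\,\sigma_x\cdot\sigma_y+h\sum_{x\in\Lambda}\eta_x\sigma_x^1\Big)\prod_{x\in\Lambda}d\sigma_x,
\]
where $d\sigma_x$ is the uniform probability measure on the sphere. We write $\langle\cdot\rangle_{\Lambda,\beta,h}$ for its expectation. The cases $N=1,2,3$ are the Ising, XY and Heisenberg models. With $\Lambda_L=\{1,\dots,L\}^d$, the quenched pressure, the magnetisation and the critical point are
\begin{gather*}
p(\beta,h)=\lim_{L\to\infty}L^{-d}\,\E\log Z_{\Lambda_L}(\beta,h),\qquad m(\beta,h)=\partial_h^+p(\beta,h),\\
m^*(\beta)=m(\beta,0),\qquad \beta_c=\inf\{\beta\geq 0:m^*(\beta)>0\}.
\end{gather*}

The family \eqref{eq:J} contains the standard disordered versions of the ferromagnet with power-law interactions. Site dilution corresponds to Bernoulli $\eta$, and bond dilution to two-valued $\xi$. By choosing $K$ one obtains any nearest-neighbour random-bond model with couplings of finite mean, including layered and quasi-periodic ones, together with an arbitrarily weak tail. Without disorder, the tail is expected to govern the critical behaviour only when $\alpha$ is below a threshold close to $\min\{d,2\}$, see \cite{FMN,Sak}. Disorder may change the critical exponents \cite{Har,WH}, but the transition is expected to remain continuous, meaning that $m^*(\beta_c)=0$. Some restriction is needed. For the Ising chain with $\alpha=d=1$ the magnetisation jumps, as predicted by Thouless \cite{Tho} and proved by Aizenman, Chayes, Chayes and Newman \cite{ACCN88}.

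For the Ising model without disorder, continuity was proved for reflection positive couplings by Aizenman and Fern\'andez \cite{AF} in the mean-field regime, and by Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} well beyond it. Both works rest on the infrared bound, which is not available in a random environment. For long-range Bernoulli percolation with $\alpha<d$, continuity is due to Berger \cite{Ber}, and Hutchcroft \cite{Hut} obtained power-law bounds at criticality. Wu and Yang \cite{WY} recently treated the nearest-neighbour random cluster model with $1<q<2$. Their argument uses the domain Markov property, which is lost on averaging over the environment. For disordered ferromagnets, much is known about the location of the transition \cite{CCF,ACCN87} and about the ordered phase \cite{Wou}. The rounding theorem of Aizenman and Wehr \cite{AW} removes, in low dimensions, jumps of the quantity conjugate to the disorder, which for random bonds is the energy. We know of no earlier proof that the magnetisation of a disordered model of the form \eqref{eq:J} vanishes at $\beta_c$.

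Our main input is the Lee--Yang theorem, in the following form.
\begin{quote}
\textbf{(LY)} For every finite set $V$, all $J_{xy}\geq0$, and all $h_x\in\C$ with $\Re h_x>0$,
\[
\int\exp\Big(\sum_{\{x,y\}\subset V}J_{xy}\,\sigma_x\cdot\sigma_y+\sum_{x\in V}h_x\sigma^1_x\Big)\prod_{x\in V}d\sigma_x\neq0.
\]
\end{quote}
This is classical for $N\leq3$, see \cite{LY,SF,DN,LS}. Proofs for all $N$ have been announced in \cite{LYa,LYb}. Throughout, $N$ is any integer for which \textbf{(LY)} holds.

Our first result is that the model orders at low temperature, however small $\rho$ is. For earlier results of this kind without disorder, see \cite{Dys69,KP,FILS}.

\begin{thm}\label{thm:order}
Let $\alpha<d$. Then $m^*(\beta)\to\rho$ as $\beta\to\infty$. In particular, $\beta_c<\infty$.
\end{thm}

The main result of the paper is that the transition is continuous, with a power-law modulus of continuity. We set
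\[
\kappa=\frac{d-\alpha}{3d+\alpha}.
\]

\begin{thm}\label{thm:main}
Let $\alpha<d$. Then $m^*$ is continuous on $[0,\infty)$, and in particular $m^*(\beta_c)=0$. Moreover, for every compact $I\subset(0,\infty)$ there exists $C>0$ such that, for all distinct $\beta,\beta'\in I$ and all $h\in(0,1]$,
\begin{align}
0\leq m(\beta,h)-m^*(\beta)&\leq C\,h^{\kappa}\log(2/h),\label{eq:holderh}\\
|m^*(\beta)-m^*(\beta')|&\leq C\,|\beta-\beta'|^{\frac{d-\alpha}{4d}}\log\big(2+|\beta-\beta'|^{-1}\big).\label{eq:holderb}
\end{align}
The constant in \eqref{eq:holderh} does not depend on the law of $(\eta,K)$.
\end{thm}

The condition $\alpha<d$ covers the whole long-range regime $\alpha<\min\{d,2\}$. For $d\geq3$ it also covers $2<\alpha<d$, where the model is expected to have short-range critical behaviour.

The proof is a deterministic argument at the level of the pressure. Inside each box of side $r$ we split off a constant coupling of order $r^{-d-\alpha}$. What remains is still ferromagnetic, and we make no attempt to understand it. As in the work of Lebowitz and Penrose \cite{LP}, the constant coupling can be replaced by one self-consistent field per box, at a cost of about $r^{-d}$ per vertex. We then use \textbf{(LY)} to show that the resulting mean-field magnetisation grows by at most a constant times $(hr^\alpha)^{1/3}$ between the fields $0$ and $h$, whatever the remaining couplings are. Both errors are small when $r^{-d}\ll h\ll r^{-\alpha}$, and this window exists precisely when $\alpha<d$.

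The mean-field step is modelled on results from random matrix theory. These are the $1/3$-H\"older regularity of free convolution with a semicircle, due to Biane \cite{Bia}, its vector version due to Ajanki, Erd\H os and Kr\"uger \cite{AEK}, and the contraction argument of Helton, Rashid Far and Speicher \cite{HRS}. For earlier uses of \textbf{(LY)} to control correlations in a field, see \cite{FR} and the references therein.

The same estimate identifies the spontaneous magnetisation with the long-range order of the zero-field measure. In general only one inequality between them is known \cite{Gri}. Write $M_L=\sum_{x\in\Lambda_L}\eta_x\sigma_x$, and let $|\cdot|$ be the Euclidean norm.

\begin{thm}\label{thm:lro}
Let $\alpha<d$ and $\beta>0$. Under the averaged measure $\E\langle\cdot\rangle_{\Lambda_L,\beta,0}$, the variable $L^{-d}|M_L|$ converges in probability to $m^*(\beta)$.
\end{thm}

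Our last result shows that Theorem \ref{thm:main} fails beyond $\alpha=d$, in every dimension.

\begin{thm}\label{thm:jump}
Let $N=1$, $\alpha>d$, $w(x)=|x|_\infty^{-d-\alpha}$ and $\xi\equiv1$. There is an ergodic environment $(\eta,K)$ as above for which $\beta_c=1$ and $m^*(1)>0$.
\end{thm}

\begin{rem}
For $N=1$, the FKG inequality and convexity give $m^*(\beta)=\E[\eta_0\langle\sigma_0\rangle^+_\beta]$ in the usual way, where $\langle\cdot\rangle_\beta^+$ is the infinite-volume plus state at zero field. Theorem \ref{thm:main} therefore implies that the Gibbs measure at $\beta_c$ is almost surely unique. We do not expect the exponents in Theorem \ref{thm:main} to be optimal.
\end{rem}

Our results say nothing about finite-range interactions. The environment of Theorem \ref{thm:jump} is strongly correlated, so a proof of continuity for $\alpha>d$ has to use the mixing properties of the disorder. The following remains open.

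\begin{qtn*}
For the Ising model on $\Z^d$, $d\geq3$, with i.i.d.\ nonnegative nearest-neighbour couplings, is it true that $m^*(\beta_c)=0$?
\end{qtn*}

\subsection{Paper organisation}

Section \ref{sec:basic} collects three elementary facts about the model. In Section \ref{sec:LY} we derive the strict Schwarz lemma from \textbf{(LY)}, and in Section \ref{sec:block} we use it to prove our key finite-volume inequality. Theorems \ref{thm:order} and \ref{thm:main} are proved in Section \ref{sec:cont}, and Theorem \ref{thm:lro} in Section \ref{sec:lro}. Section \ref{sec:jump} contains the construction behind Theorem \ref{thm:jump}.

\section{Basic facts about the model}\label{sec:basic}

We begin with notation for deterministic systems. Given a finite set $V$, couplings $J_{xy}\geq0$ and a vector field $\bh\in(\C^N)^V$, let
\[
Z_J(\bh)=\int\exp\Big(\sum_{\{x,y\}\subset V}J_{xy}\,\sigma_x\cdot\sigma_y+\sum_{x\in V}\bh_x\cdot\sigma_x\Big)\prod_{x\in V}d\sigma_x .
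\]
For $h\in\C^V$, or for a single number $h$, we write $Z_J(h)$ when $\bh_x=h_xe_1$. We also set $\psi(z)=\int e^{z\sigma^1}d\sigma$.

\subsection{The pressure}

Let $\bar J=\frac12\sum_y\E[J_{0y}]$, which is finite.

\begin{lem}\label{lem:pressure}
The variables $L^{-d}\log Z_{\Lambda_L}(\beta,h)$ converge in $L^1$ to the constant $p(\beta,h)$. The function $p$ is convex, non-decreasing and $\rho$-Lipschitz in $h$, and it is $\bar J$-Lipschitz in $\beta$.
\end{lem}

\begin{proof}
Cut $\Lambda_L$ along a grid of mesh $\ell$. This changes $\log Z_{\Lambda_L}$ by at most $\beta$ times the sum of the deleted couplings. Averaging over the $\ell^d$ positions of the grid, we find that
\[
\E\Big|L^{-d}\log Z_{\Lambda_L}-L^{-d}\sum_{x\in\Lambda_L}\ell^{-d}\log Z_{x+\Lambda_\ell}\Big|\leq\beta\sum_y\E[J_{0y}]\min\Big\{1,\frac{d|y|_\infty}\ell\Big\}+o(1)
\]
as $L\to\infty$. The environment $(\eta,K,\xi)$ is ergodic, so the spatial average converges in $L^1$ to a constant. Letting $\ell\to\infty$ proves the convergence. The other assertions hold in finite volume after taking expectations.
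\end{proof}

\subsection{Aligning the field}

The next lemma reduces vector fields to scalar ones.

\begin{lem}\label{lem:align}
For every $\bh\in(\R^N)^V$ we have $Z_J(\bh)\leq Z_J((|\bh_x|)_{x\in V})$. The function $Z_J(h)$ is non-decreasing in each coordinate of $h\in[0,\infty)^V$. Moreover, for every number $h\geq0$,
\begin{equation}\label{eq:free}
Z_J(h)\geq\psi(h)^{|V|}Z_J(0).
\end{equation}
\end{lem}

\begin{proof}
The integral of $\prod_{i=1}^k(y_i\cdot\sigma)$ over the sphere vanishes for odd $k$. For even $k$ it is a positive multiple of the sum, over pairings of $\{1,\dots,k\}$, of the products of the corresponding $y_i\cdot y_j$. Expand the exponential and integrate the spins one at a time. This expresses $Z_J(\bh)$ as a power series with nonnegative coefficients in the variables $\bh_x\cdot\bh_y$, and the first two assertions follow. For \eqref{eq:free}, average the first assertion over fields $\bh_x$ that are independent and uniform on the sphere of radius $h$.
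\end{proof}

\subsection{Averaging part of the bond disorder}

The variables $\xi_{xy}$ may vanish. The following lemma allows us to trade a small part of each of them for its mean.

\begin{lem}\label{lem:average}
Consider the model on $\Lambda$ with $w(x-y)$ replaced by deterministic weights $w'_{xy}\in[0,w(x-y)]$, and let $Z$ be its partition function. Let $E$ be a set of pairs in $\Lambda$, and let $0\leq b\leq\min_Ew'$. Let $\widetilde Z$ be obtained by replacing $\xi_{xy}w'_{xy}$ with $\xi_{xy}(w'_{xy}-b)+b$ for every pair in $E$. Then
\[
|\E\log Z-\E\log\widetilde Z|\leq\beta^2\varsigma^2\,b\,|\Lambda|\sum_xw(x).
\]
Moreover, for every pair $\{x,y\}\subset\Lambda$,
\begin{equation}\label{eq:cov}
0\leq\E\big[\eta_x\eta_y(\xi_{xy}-1)\langle\sigma_x\cdot\sigma_y\rangle\big]\leq\beta\varsigma^2w(x-y).
\end{equation}
\end{lem}

\begin{proof}
The derivative of $\langle\sigma_x\cdot\sigma_y\rangle$ with respect to the coefficient of $\sigma_x\cdot\sigma_y$ in the exponent is a variance, and lies in $[0,1]$. Hence, with all other randomness fixed, $\langle\sigma_x\cdot\sigma_y\rangle$ is a non-decreasing and $\beta w(x-y)$-Lipschitz function of $\xi_{xy}$. This gives \eqref{eq:cov}.

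Now interpolate using $\xi_{xy}(w'_{xy}-t)+t$ with $t\in[0,b]$. The derivative of the expected logarithm of the partition function equals $-\beta$ times the sum over $E$ of the expectations in \eqref{eq:cov}, and \eqref{eq:cov} remains valid along the interpolation.
\end{proof}

\section{A strict Schwarz lemma via Lee--Yang theory}\label{sec:LY}

Let $V$ be partitioned into $n$ blocks, each with at most $v$ vertices, and let $J\geq0$. For $u=(u_B)\in\C^n$ with $\Re u_B>0$, apply the field $u_Be_1$ to every vertex of the block $B$, and define
\begin{equation}\label{eq:defm}
m_B(u)=\frac1v\,\partial_{u_B}\log Z_J(u),\qquad\chi_{BC}(u)=\partial_{u_C}m_B(u).
\end{equation}
By \textbf{(LY)}, these functions are holomorphic. For real $u$, the matrix $\chi$ is real and symmetric, and $m_B\in[0,1]$ by Lemma \ref{lem:align}. The aim of this section is the following bound.

\begin{prop}\label{prop:schwarz}
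For every $u\in(0,\infty)^n$ and every block $B$,
\[
\sum_C|\chi_{BC}(u)|\,u_C\leq m_B(u)\Big(1-\frac12m_B(u)^2\Big).
\]
\end{prop}

The ordinary Schwarz lemma would give $m_B$ on the right-hand side. The cubic correction is what produces the exponent $1/3$ in the next section. We need two lemmas, the first of which is a known type of consequence of \textbf{(LY)}, compare \cite{LS}.

\begin{lem}\label{lem:positive}
If $\Re h_y>0$ for every $y\in V$, then $\Re\partial_{h_x}\log Z_J(h)\geq0$ for every $x\in V$.
\end{lem}

\begin{lem}\label{lem:onevar}
Let $f$ be holomorphic on $\{\Re\zeta>0\}$, with $\Re f\geq0$ and $f((0,\infty))\subset[0,1]$. Then $f'(1)\leq f(1)(1-f(1)^2/2)$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:schwarz} assuming Lemmas \ref{lem:positive} and \ref{lem:onevar}]
Choose $\eps_C\in\{\pm1\}$ such that $\eps_C\chi_{BC}(u)=|\chi_{BC}(u)|$, and let $f(\zeta)=m_B\big((u_C\zeta^{\eps_C})_C\big)$. Both $\zeta\mapsto\zeta$ and $\zeta\mapsto1/\zeta$ preserve the right half-plane, so Lemma \ref{lem:positive} shows that $f$ satisfies the assumptions of Lemma \ref{lem:onevar}. It remains to note that $f(1)=m_B(u)$ and $f'(1)=\sum_C|\chi_{BC}(u)|u_C$.
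\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:positive}]
The function $\theta\mapsto\psi(i\theta)$ is a constant multiple of $\theta^{1-N/2}$ times the Bessel function of order $N/2-1$, so it has a simple zero $\theta>0$. Add a new vertex to $V$, couple it only to $x$ with strength $\eps>0$, and give it the field $i\theta+\eps z$, where $\Re z>0$. Integrating out the new spin $\tau$ produces the factor
\[
\int\exp\big(i\theta\tau^1+\eps(ze_1+\sigma_x)\cdot\tau\big)\,d\tau=\eps\,\psi'(i\theta)\,(z+\sigma_x^1)+O(\eps^2).
\]
As $\eps\to0$, the enlarged partition function divided by $\eps$ therefore converges to
\[
\psi'(i\theta)\,Z_J(h)\,\big(z+\partial_{h_x}\log Z_J(h)\big),
\]
locally uniformly in $z$. This limit is not identically zero. By \textbf{(LY)} and Hurwitz's theorem it has no zero with $\Re z>0$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:onevar}]
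We may assume that $f(1)>0$. Apply the Herglotz representation in the variable $z=(\zeta-1)/(\zeta+1)$. Since $f$ is real on the real axis, the representing measure is symmetric. With $t=\sin^2(\theta/2)$, the symmetrised kernel is
\[
\frac{1-z^2}{1-2z\cos\theta+z^2}=\frac\zeta{1+t(\zeta^2-1)}.
\]
Hence there is a probability measure $\nu$ on $[0,1]$ such that
\[
f(\zeta)=f(1)\int\frac\zeta{1+t(\zeta^2-1)}\,\nu(dt).
\]
Let $\bar t$ be the mean of $\nu$, so that $f'(1)=f(1)(1-2\bar t)$. Jensen's inequality at $\zeta=2/f(1)$ gives
\[
1\geq f(\zeta)\geq\frac2{1+\bar t(\zeta^2-1)}.
\]
Thus $\bar t\geq\zeta^{-2}=f(1)^2/4$.
\end{proof}

\section{Comparison with a block mean-field model}\label{sec:block}

In this section we prove the inequality on which Theorems \ref{thm:order}--\ref{thm:lro} rest. It holds for an arbitrary finite ferromagnet.

\begin{prop}\label{prop:block}
Let $V$ be partitioned into $n$ blocks, each with at most $v$ vertices. Let $J\geq0$, and assume that $J_{xy}\geq a>0$ whenever $x\neq y$ lie in the same block. Then, for every $h\geq0$,
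\[
\log Z_J(2h)-2\log Z_J(h)+\log Z_J(0)\leq6nv\,(av)^{-1/3}h^{4/3}+2nN\log\big(3+3\sqrt a\,v\big).
\]
\end{prop}

Let $J'\geq0$ be obtained from $J$ by subtracting $a$ from every coupling inside a block. Write $s=av$. For $h\geq0$, define the block mean-field pressure
\begin{equation}\label{eq:Phi}
\Phi(h)=\max_{u\in[0,\infty)^n}\Big[\log Z_{J'}(u)-\frac1{2a}\sum_B(u_B-h)^2\Big].
\end{equation}
The maximum is attained, because $\log Z_{J'}$ grows at most linearly. The proposition follows from two properties of $\Phi$.

\begin{lem}\label{lem:compare}
For every $h\geq0$,
\[
0\leq\log Z_J(h)+\frac{a|V|}2-\Phi(h)\leq nN\log\big(3+3\sqrt a\,v\big).
\]
\end{lem}

\begin{lem}\label{lem:regular}
The function $\Phi$ is continuous on $[0,\infty)$ and smooth on $(0,\infty)$, where $0\leq\Phi'\leq nv$. For $0<h\leq s$,
\[
\Phi''(h)\leq2nv\,s^{-1/3}h^{-2/3}.
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:block} assuming Lemmas \ref{lem:compare} and \ref{lem:regular}]
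By Lemma \ref{lem:compare}, it suffices to show that
\[
\Phi(2h)-2\Phi(h)+\Phi(0)=\int_0^h\big(\Phi'(y+h)-\Phi'(y)\big)\,dy\leq6nv\,s^{-1/3}h^{4/3}.
\]
If $2h\leq s$, the integrand is at most $\int_0^h2nv\,s^{-1/3}t^{-2/3}dt=6nv(h/s)^{1/3}$. If $2h>s$, it is at most $nv\leq nv(2h/s)^{1/3}$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:compare}}

Let $M_B=\sum_{x\in B}\sigma_x$. Since $|\sigma_x|=1$, the couplings that were subtracted inside $B$ contribute $\frac a2|M_B|^2-\frac a2|B|$ to the exponent. For every $\varphi\in\R^N$,
\begin{equation}\label{eq:square}
\frac a2|M_B|^2=\varphi\cdot M_B-\frac{|\varphi|^2}{2a}+\frac{|\varphi-aM_B|^2}{2a}.
\end{equation}
For $\varphi=(\varphi_B)\in(\R^N)^n$, set
\[
G(\varphi)=\log Z_{J'}(he_1+\varphi)-\frac1{2a}\sum_B|\varphi_B|^2.
\]
Dropping the last term in \eqref{eq:square} shows that $\log Z_J(h)+a|V|/2\geq\max G$.

For the reverse bound, round each coordinate of $aM_B$ to the nearest multiple of $\sqrt a$. The result lies in a fixed set $\mathcal N$ of at most $(2+2\sqrt a\,v)^N$ points, and for this choice of $\varphi$ the last term in \eqref{eq:square} is at most $N/8$. Therefore
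\[
e^{a|M_B|^2/2}\leq e^{N/8}\sum_{\varphi\in\mathcal N}e^{\varphi\cdot M_B-|\varphi|^2/2a}.
\]
Taking the product over blocks and integrating gives
\[
\log Z_J(h)+\frac{a|V|}2\leq\max G+nN\log(3+3\sqrt a\,v).
\]

Finally, we check that $\max G=\Phi(h)$. Given $\varphi$, let $u_B=|he_1+\varphi_B|$. Then $|\varphi_B|\geq|u_B-h|$, and $Z_{J'}(he_1+\varphi)\leq Z_{J'}(u)$ by Lemma \ref{lem:align}. Both are equalities when $\varphi_B=(u_B-h)e_1$. \qed

\subsection{Proof of Lemma \ref{lem:regular}}

We have just seen that $\Phi(h)=\max G$, which is a maximum of $|V|$-Lipschitz functions of $h$. So $\Phi$ is continuous. Let $h>0$, and define $m_B$ and $\chi$ by \eqref{eq:defm} for the couplings $J'$.

The derivative in $u_B$ of the function maximised in \eqref{eq:Phi} is $vm_B(u)-(u_B-h)/a$, which is positive when $u_B<h$. Every maximiser is thus an interior point, and solves
\begin{equation}\label{eq:fixed}
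u_B=h+s\,m_B(u)\qquad\text{for every block }B.
\end{equation}
We first show that \eqref{eq:fixed} has only one solution. In the coordinates $\ell_B=\log u_B$, it is the fixed point equation of the map $\ell\mapsto(\log(h+s\,m_B(e^\ell)))_B$ on $\R^n$. By Proposition \ref{prop:schwarz}, the absolute row sums of the Jacobian of this map are
\[
\frac{s\sum_C|\chi_{BC}|u_C}{h+s\,m_B}\leq\frac{s\,m_B}{h+s\,m_B}\leq\frac s{h+s}<1.
\]
The map is therefore a contraction for the supremum norm. Denote the unique solution by $u(h)$.

Next we bound the matrix $\chi=\chi(u(h))$. Let $y\in\R^n$. By the inequality $2|y_By_C|\leq y_B^2u_C/u_B+y_C^2u_B/u_C$, the symmetry of $\chi$ and Proposition \ref{prop:schwarz},
\[
\sum_{B,C}\chi_{BC}\,y_By_C\leq\sum_B\frac{y_B^2}{u_B}\sum_C|\chi_{BC}|u_C\leq\sum_By_B^2\,\frac{m_B}{u_B}\Big(1-\frac{m_B^2}2\Big).
\]
Equation \eqref{eq:fixed} gives $s\,m_B/u_B=1-h/u_B$. Hence the smallest eigenvalue of $I-s\chi$ is at least
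\begin{equation}\label{eq:gap}
\min_B\Big[1-\Big(1-\frac h{u_B}\Big)\Big(1-\frac{m_B^2}2\Big)\Big]\geq\min_B\max\Big\{\frac h{u_B},\frac{m_B^2}2\Big\}>0.
\end{equation}
By the implicit function theorem, $u(h)$ is smooth and $u'(h)=(I-s\chi)^{-1}\mathbf 1$. Consequently,
\[
\Phi'(h)=\frac1a\sum_B(u_B-h)=v\sum_Bm_B\in[0,nv],\qquad\Phi''(h)\leq\frac1a\,\mathbf 1\cdot(I-s\chi)^{-1}\mathbf 1.
\]

Suppose now that $h\leq s$, and let $\tau=(h/s)^{1/3}\leq1$. If $m_B\geq\tau$, then $m_B^2/2\geq\tau^2/2$. If $m_B<\tau$, then $u_B\leq s\tau^3+s\tau\leq2s\tau$, and so $h/u_B\geq\tau^2/2$. Thus \eqref{eq:gap} is at least $\tau^2/2$, and
\[
\Phi''(h)\leq\frac{2n}{a\tau^2}=2nv\,s^{-1/3}h^{-2/3}.
\]
This completes the proof. \qed

\section{Continuity for $\alpha<d$ via second differences}\label{sec:cont}

We now return to the random model and assume that $\alpha<d$. For use in Section \ref{sec:lro}, we allow $w(x-y)$ to be replaced by deterministic weights satisfying
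\begin{equation}\label{eq:admissible}
\tfrac12w(x-y)\leq w'_{xy}\leq w(x-y).
\end{equation}
Let $p_L(h)=L^{-d}\,\E\log Z_{\Lambda_L}(\beta,h)$ for these weights, and set
\[
q_L(h)=\frac{p_L(h)-p_L(0)}h,\qquad D_L(h)=p_L(2h)-2p_L(h)+p_L(0).
\]
We define $q$ and $D$ in the same way from $p$. By convexity, $q_L$ and $q$ are non-decreasing, and $q(h)\downarrow m^*(\beta)$ as $h\downarrow0$. Note also that
\begin{equation}\label{eq:dyadic}
q_L(2h)-q_L(h)=\frac{D_L(h)}{2h},\qquad q(h)-m^*(\beta)=\sum_{k\geq1}\frac{D(2^{-k}h)}{2^{1-k}h}.
\end{equation}

\begin{prop}\label{prop:second}
There exists $C=C(d,N,\alpha,c_0,w,\varsigma)$ such that, for all $\beta,h>0$, all integers $1\leq r\leq L$ and all weights satisfying \eqref{eq:admissible},
\begin{equation}\label{eq:second}
D_L(h)\leq C\Big(\beta^{-1/3}r^{\alpha/3}h^{4/3}+r^{-d}\log(2+\beta r^d)+\beta^2r^{-d-\alpha}\Big).
\end{equation}
\end{prop}

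\begin{proof}
Partition $\Lambda_L$ into $n\leq(2L/r)^d$ boxes with sides at most $r$, and let $v=r^d$. By \eqref{eq:tail} and \eqref{eq:admissible}, every pair inside a box has weight at least $b=\frac12c_0r^{-d-\alpha}$. Apply Lemma \ref{lem:average} to these pairs. This changes $D_L(h)$ by at most $C\beta^2r^{-d-\alpha}$.

After this change, any two occupied vertices of the same box interact with strength at least $a=\beta b$. Unoccupied vertices do not contribute to the partition function. We may therefore apply Proposition \ref{prop:block} to the set of occupied vertices, for each realisation of the environment. Since $av=\frac12c_0\beta r^{-\alpha}$ and $nv\leq2^dL^d$, taking expectations gives \eqref{eq:second}.
\end{proof}

Let $I\subset(0,\infty)$ be compact, $\beta\in I$ and $h\in(0,1]$. Choose $r=\lceil h^{-4/(3d+\alpha)}\rceil$. Since $1+\kappa=4d/(3d+\alpha)$, the estimate \eqref{eq:second} becomes
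\begin{equation}\label{eq:key}
D_L(h)\leq C_I\,h^{1+\kappa}\log(2/h)\qquad\text{whenever }L\geq h^{-4/(3d+\alpha)}.
\end{equation}
The constant does not depend on the law of $(\eta,K)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Letting $L\to\infty$ in \eqref{eq:key} and summing in \eqref{eq:dyadic}, we obtain
\begin{equation}\label{eq:qm}
0\leq q(h)-m^*(\beta)\leq Ch^\kappa\log(2/h)
\end{equation}
for $\beta\in I$ and $h\in(0,1]$. By convexity,
\[
m^*(\beta)\leq m(\beta,h)\leq\frac{p(\beta,2h)-p(\beta,h)}h=q(h)+\frac{D(h)}h,
\]
which proves \eqref{eq:holderh}.

By Lemma \ref{lem:pressure}, $q(h)$ is $(2\bar J/h)$-Lipschitz as a function of $\beta$. Together with \eqref{eq:qm}, this gives
\[
|m^*(\beta)-m^*(\beta')|\leq Ch^\kappa\log(2/h)+\frac{2\bar J\,|\beta-\beta'|}h.
\]
Take $h=\min\{1,|\beta-\beta'|^{1/(1+\kappa)}\}$. As $\kappa/(1+\kappa)=(d-\alpha)/4d$, we obtain \eqref{eq:holderb}.

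It remains to consider $\beta=0$. There $q(h)=\rho\log\psi(h)/h\leq h/2$. Hence $m^*(\beta)\leq h/2+2\bar J\beta/h$ for all $\beta\geq0$ and $h>0$, so that $m^*(0)=0$ and $m^*$ is continuous at $0$. Since $m^*$ is continuous and vanishes on $[0,\beta_c)\cup\{0\}$, it vanishes at $\beta_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Since $\alpha<d$, we can choose $\gamma$ with $2/(d+\alpha)<\gamma<1/\alpha$. Fix $h>0$. For $t\in(0,h]$ and $\beta$ large, apply \eqref{eq:second} at the field $t$, with $r=\lceil\beta^\gamma t^{-4/(3d+\alpha)}\rceil$ and $L\to\infty$. This gives
\[
D(t)\leq C_h\Big(\beta^{(\gamma\alpha-1)/3}+\beta^{-\gamma d}\log\beta+\beta^{2-\gamma(d+\alpha)}\Big)\,t^{1+\kappa}\log(2h/t).
\]
The bracket tends to $0$ as $\beta\to\infty$, so \eqref{eq:dyadic} shows that $q(h)-m^*(\beta)\to0$. On the other hand, $q(h)\geq\rho\log\psi(h)/h$ for every $\beta$, by \eqref{eq:free}. Therefore
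\[
\liminf_{\beta\to\infty}m^*(\beta)\geq\rho\,\frac{\log\psi(h)}h.
\]
The right-hand side tends to $\rho$ as $h\to\infty$, and $m^*\leq\rho$ by Lemma \ref{lem:pressure}.
\end{proof}

\section{Long-range order at zero field}\label{sec:lro}

In this section we prove Theorem \ref{thm:lro}. We fix $\beta>0$, and write $m^*=m^*(\beta)$, $M=M_L$ and $\langle\cdot\rangle=\langle\cdot\rangle_{\Lambda_L,\beta,0}$. The main step is a lower bound on the second moment.

\begin{lem}\label{lem:moment}
We have $\liminf_{L\to\infty}L^{-2d}\,\E\langle|M|^2\rangle\geq(m^*)^2$.
\end{lem}

\begin{proof}
We may assume that $m^*>0$. Let
\[
b=\tfrac12c_0L^{-d-\alpha},\qquad a=\beta b,\qquad h=aL^dm^*.
\]
The weights $w'_{xy}=w(x-y)-b$ satisfy \eqref{eq:admissible} on $\Lambda_L$. Let $Z$ and $Z'$ be the partition functions with weights $w$ and $w'$, and let $q_L$ refer to $w'$.

We claim that $\liminf_Lq_L(h)\geq m^*$. The field $h$ is of order $L^{-\alpha}$, and $4\alpha<3d+\alpha$. So, for large $L$, the bound \eqref{eq:key} applies to all fields in $[h,1]$. Fix $h_1\in(0,1/2]$, and choose $k$ with $h_1\leq2^kh<2h_1$. By \eqref{eq:dyadic},
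\[
q_L(h)\geq q_L(2^kh)-Ch_1^\kappa\log(2/h_1)\geq q_L(h_1)-Ch_1^\kappa\log(2/h_1).
\]
Passing from $w$ to $w'$ changes $p_L$ by at most $aL^d$, which tends to $0$. Hence $q_L(h_1)\to q(h_1)\geq m^*$, and the claim follows on letting $h_1\to0$.

Now apply Lemma \ref{lem:average} with the weights $w$ and with $E$ the set of all pairs. The resulting partition function $\widetilde Z$ is that of the model with weights $w'$ and an additional coupling $a$ between all occupied vertices. Since $\frac a2|M|^2\geq hM^1-h^2/2a$, we have $\widetilde Z(0)\geq e^{-aL^d/2-h^2/2a}Z'(h)$. Therefore
\[
\E\log Z(0)-\E\log Z'(0)\geq L^dh\,q_L(h)-\frac{h^2}{2a}-CaL^d\geq\frac a2L^{2d}\big((m^*)^2-o(1)\big).
\]
On the other hand, Jensen's inequality and \eqref{eq:cov} give
\[
\E\log Z(0)-\E\log Z'(0)\leq a\sum_{\{x,y\}\subset\Lambda_L}\E\big[\eta_x\eta_y\xi_{xy}\langle\sigma_x\cdot\sigma_y\rangle\big]\leq\frac a2\,\E\langle|M|^2\rangle+CaL^d.
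\]
Comparing the two displays proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lro}]
For the upper tail we follow Griffiths \cite{Gri}. Let $\eps>0$, and choose $h>0$ with $q(h)<m^*+\eps$. By Markov's inequality,
\[
\big\langle\mathbf 1\{M^1\geq(m^*+\eps)L^d\}\big\rangle\leq e^{-h(m^*+\eps)L^d}\,\frac{Z_{\Lambda_L}(\beta,h)}{Z_{\Lambda_L}(\beta,0)},
\]
and this tends to $0$ in probability by Lemma \ref{lem:pressure}. By $O(N)$ invariance, the same holds for the component of $M$ along any fixed unit vector. Using a finite net of directions, we deduce that $X_L=L^{-d}|M|$ exceeds $m^*+2\eps$ with averaged probability tending to $0$.

Since $0\leq X_L\leq1$, every subsequential limit in law of $X_L$ is supported on $[0,m^*]$. By Lemma \ref{lem:moment}, its second moment is at least $(m^*)^2$. It is therefore the point mass at $m^*$.
\end{proof}

\section{Discontinuity for $\alpha>d$ via a hierarchical environment}\label{sec:jump}

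We now prove Theorem \ref{thm:jump}. The idea is to make the tail ineffective by surrounding every large cube with an empty layer, and to let $K$ produce a jump. The mechanism of the jump is that of Dyson's hierarchical model \cite{Dys71}.

\subsection{The environment}

Let $\mathcal P_0$ be the partition of $\Z^d$ into singletons. Obtain $\mathcal P_{k+1}$ by grouping the cubes of $\mathcal P_k$ into cubes of twice the side, choosing one of the $2^d$ possible grids uniformly and independently at each level. Let $Q_k(x)$ be the cube of $\mathcal P_k$ containing $x$. Its subcubes in $\mathcal P_{k-1}$ are called its children.

Since $\alpha>d$, we can fix $\gamma$ with $(d-1)/(\alpha-1)<\gamma<1$. We say that $x$ is \emph{removed at level $k$} if its distance to the complement of $Q_k(x)$ is at most $2^{\gamma k}$. The proportion of each cube removed in this way is at most $2d\,2^{(\gamma-1)k}$. Fix $k_0$ such that these bounds sum to at most $1/2$ over $k\geq k_0$. Declare $x$ occupied if it is not removed at any level $k\geq k_0$, so that $\rho\geq1/2$.

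We define $K$ by giving a root to every cube that contains an occupied vertex. An occupied vertex is the root of its own cube in $\mathcal P_0$. In a cube of $\mathcal P_{k+1}$, choose uniformly and independently one of the children that have a root, and make its root the root of the cube. Join it to the root of each other such child by an edge with
\[
K_{xy}=t_k:=\tfrac12\log\big((k+3)\log^2(k+3)\big).
\]
All remaining $K_{xy}$ are zero. The environment is stationary, and $\sum_y\E[K_{0y}]\leq2\sum_kt_k2^{-dk}<\infty$.

\begin{lem}\label{lem:geometry}
\begin{enumerate}
\item[(i)] For $k\geq k_0$, the sum of $w(x-y)$ over occupied $x\in Q_k(0)$ and all $y\notin Q_k(0)$ is at most $\eps_k$, where $(\eps_k)$ is deterministic and summable.
\item[(ii)] Almost surely, for all large $k$, every child of $Q_{k+1}(0)$ contains an occupied vertex.
\end{enumerate}
\end{lem}

\begin{proof}
A vertex at distance $j$ from the complement of $Q_k(0)$ contributes at most $Cj^{-\alpha}$ to the sum in (i). There are at most $2d\,2^{k(d-1)}$ such vertices, and they can be occupied only if $j>2^{\gamma k}$. So we may take $\eps_k=C2^{k(d-1-\gamma(\alpha-1))}$, which is summable by the choice of $\gamma$.

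For (ii), levels up to $k$ remove at most half of each child of $Q_{k+1}(0)$. If some child has no occupied vertex, the levels above $k$ must therefore remove a proportion at least $2^{-d-1}$ of $Q_{k+1}(0)$. The expected proportion they remove is at most $C2^{(\gamma-1)k}$. We conclude by Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:jump}}

Condition on the partitions, and assume that $0$ is occupied. Let $A_k$ be the event that $Q_k(0)$ is not the chosen child of $Q_{k+1}(0)$. These events are independent, and by Lemma \ref{lem:geometry}(ii) they have probability at least $1/2$ for all large $k$. On $A_k$, exactly one edge of $K$ leaves $Q_k(0)$, and it has strength $t_k$.

Let $\beta\geq1$. Almost surely, infinitely many $A_k$ occur. The successive roots of the cubes $Q_k(0)$ then form an infinite self-avoiding path from $0$, which uses at most one edge of each level. By Griffiths' inequality we may discard all other couplings, so that
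\[
\langle\sigma_0\rangle^+_\beta\geq\prod_{k\geq0}\tanh t_k>0.
\]
The product is positive because $\sum_ke^{-2t_k}<\infty$.

Let $\beta<1$. By the Edwards--Sokal coupling and comparison with Bernoulli percolation \cite[Chapters 1 and 3]{GG}, $\langle\sigma_0\rangle^+_\beta$ is at most the probability that $0$ lies in an infinite cluster when each pair is open independently with probability $1-e^{-2\beta J_{xy}}$. We split each pair into two independent edges, one for $w$ and one for $K$.

By Lemma \ref{lem:geometry}(i) and the Borel--Cantelli lemma, no open $w$-edge leaves $Q_k(0)$ once $k$ is large. Consider now the event that $A_k$ occurs and the $K$-edge leaving $Q_k(0)$ is closed. These events are independent, and for large $k$ they have probability at least $\frac12e^{-2\beta t_k}$. Since $\beta<1$, this is not summable, so infinitely many of them occur. Hence the cluster of $0$ is finite, and $\langle\sigma_0\rangle^+_\beta=0$ almost surely.

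By stationarity, these conclusions hold almost surely at every occupied vertex, for $\beta=1$ and for all rational $\beta<1$. By monotonicity they extend to all $\beta$. They therefore hold in almost every ergodic component of the law of $(\eta,K)$. Choose such a component with $\rho>0$ and $\sum_y\E[K_{0y}]<\infty$. For this environment, $m^*(\beta)=\E[\eta_0\langle\sigma_0\rangle_\beta^+]$ vanishes for $\beta<1$ and is positive at $\beta=1$. \qed

\end{document}
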